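\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Motivated cycles and Jacquet--Langlands]{Motivated cycles and the Jacquet--Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

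\begin{abstract}
We prove that the Jacquet--Langlands correspondence between two quaternionic Shimura varieties with the same ramification at infinity is induced by a motivated cycle in the sense of Andr\'e. This holds over every totally real field and in all cohomological weights. In particular, the correspondence is given by an absolute Hodge cycle, and the Lefschetz standard conjecture implies that it is given by an algebraic cycle.
\end{abstract}

\maketitle

\section{Introduction}

By the Jacquet--Langlands correspondence, a Hilbert modular eigenform can contribute to the cohomology of the Shimura varieties of several quaternion algebras. If two of these algebras are split at the same real places, then the two contributions have the same Hodge numbers and the same $L$-function, and the Tate conjecture predicts that they are identified by an algebraic cycle. For Shimura curves and parallel weight $2$ this follows from the isogeny theorem of Faltings \cite{faltings}. In higher weight or higher dimension no general construction of such a cycle is known, even for a modular curve and a Shimura curve over $\Q$.

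The strongest general result that we know of is due to Ichino and Prasanna \cite{iphodge}. For forms with trivial central character, and for algebras which are ramified at some real place, they realized the correspondence by a \emph{Hodge class}. Assuming a conjecture of Kottwitz on unitary Shimura varieties, they also showed that the $\ell$-adic images of this class are Galois invariant. Recall that for a cohomology class we have the implications
\[
\text{algebraic}\ \Longrightarrow\ \text{motivated}\ \Longrightarrow\ \text{absolute Hodge}\ \Longrightarrow\ \text{Hodge},
\]
where the two middle notions were introduced by Andr\'e \cite{andre} and Deligne \cite{dmos}. The construction in \cite{iphodge} is transcendental, and it leaves open whether the correspondence is absolutely Hodge, that is, whether the two motives are isomorphic in Deligne's category. We settle this question by showing that they are already isomorphic in Andr\'e's category, with no condition on the central character or on ramified real places. We do not prove unconditionally that the cycle is algebraic.

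We first state the result over $\Q$ and then pass to totally real fields.

\subsection{Modular curves and Shimura curves}

Let $f$ be a newform of even weight $k\geq 2$ for $\Gamma_0(N)$, and let $M(f)$ be its motive \cite{scholl}. If $f$ transfers to an indefinite quaternion division algebra $B'$ over $\Q$, then a Kuga--Sato variety over a Shimura curve for $B'$ carries a second motive $M(f,B')$ of rank $2$, compare \cite{besser}. We regard both as Andr\'e motives over $\Q$ with coefficients in a sufficiently large number field.

\begin{theorem}\label{theorem over Q}
The motives $M(f)$ and $M(f,B')$ are isomorphic over $\Qbar$. If $f$ does not have complex multiplication, they are isomorphic over $\Q$.
\end{theorem}

Note that this classical case is not covered by \cite{iphodge}, since no real place is ramified.

\subsection{Quaternionic Shimura varieties}

Let $F$ be a totally real field. Let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_2(\A_F)$, with weights $k_\sigma\geq 2$ of the same parity at the real places $\sigma$. If $\pi$ transfers to a quaternion algebra $B'$ which is split at exactly $d\geq1$ real places, we obtain a motive $M(\pi,B')$ of rank $2^d$ over $\Qbar$, with coefficients in a sufficiently large number field $E$. Its definition is recalled in Section~\ref{section quaternionic}. Our main result is the following.

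\begin{theorem}\label{main theorem}
Let $B_1$ and $B_2$ be quaternion algebras over $F$ which are split at the same non-empty set $\Sigma$ of real places and ramified at the other real places. Suppose that $\pi$ transfers to both. Then
\[
M(\pi,B_1)\cong M(\pi,B_2)
\]
as Andr\'e motives over $\Qbar$ with coefficients in $E$.
\end{theorem}

\begin{corollary}\label{main corollary}
In the situation of Theorem~\ref{main theorem} the following hold.
\begin{enumerate}
\item The isomorphism is an absolute Hodge cycle defined over a number field. In particular, it identifies the Betti, algebraic de Rham and $\lambda$-adic realizations, compatibly with the comparison isomorphisms.
\item If the Lefschetz standard conjecture holds, it is induced by an algebraic cycle.
\item Suppose that the two motives have models over a number field $K$ whose $\lambda$-adic realizations, for one $\lambda$, are isomorphic and absolutely irreducible on every open subgroup of the Galois group. Then these models are isomorphic over $K$.
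\end{enumerate}
\end{corollary}

\begin{remark}
Without the hypothesis in (3) we do not control the field of definition. In this one respect the Galois invariance in \cite{iphodge}, which holds over the reflex field, is more precise.
\end{remark}

\subsection{Theta classes without Fourier expansions}

Let $B$ be the quaternion algebra whose Brauer class is the sum of those of $B_1$ and $B_2$. By \cite{ipperiods}, the pair of transfers of $\pi$ is a theta lift from $B^\times$ to the unitary group of a skew-hermitian $B$-space $W$ of rank $2$. This yields a natural candidate for the cycle, namely a theta series with values in differential forms, of the kind studied by Kudla and Millson \cite{km} and by Funke and Millson \cite{fm}. If $B$ were split, the Fourier coefficients of this series would be special cycles. But $B$ is a division algebra, so there is no Fourier expansion.

As in \cite{iphodge} we pass to a larger skew-hermitian space $V\supset W$. The new point is the choice of $V$. Since $B$ is split at all real places, it is split by a totally real quadratic extension $F'/F$, and we build $V$ from a quadratic space $U$ over $F'$ of large dimension. The Shimura variety $X$ of $V$ then receives two maps
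\[
Y\longrightarrow X\longleftarrow Z,
\]
where $Y$ covers a component of the product of the two quaternionic Shimura varieties, and $Z$ is an orthogonal Shimura variety for $U$. On $Z$ and its Hecke translates the theta series does have a Fourier expansion, so its class is a combination of special cycles with coefficients. We show that these translates detect all the cohomology of $X$ in the relevant degree. As Andr\'e's category is semisimple, the theta class is therefore motivated on $X$, and hence on $Y$.

\subsection{Organization of the paper}

Section~\ref{section preliminaries} collects the facts that we need about motivated cycles, quaternionic Shimura varieties and the oscillator representation. In Section~\ref{section restriction} we construct $X$ and $Z$ and prove the injectivity of the restriction map. In Section~\ref{section theta} we show that the theta classes on $X$ are motivated. The results stated above are proved in Section~\ref{section JL}, and Section~\ref{section outlook} describes what is missing for algebraicity.

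\section{Preliminaries}\label{section preliminaries}

\subsection{Motivated cycles}

We work in Andr\'e's category of motives over $\C$, built from all smooth projective varieties, with coefficients in $\C$ unless stated otherwise. We identify a motive with its Betti realization, and we omit Tate twists, which are determined by the weights. A linear map is \emph{motivated} if it is the realization of a morphism. A vector is motivated if it is the image of $1$ under a motivated map from $\C$. We use the following results of \cite{andre}.
\begin{enumerate}
\item[(A1)] The category of motives is Tannakian and semisimple (Th\'eor\`eme~0.4).
\item[(A2)] Hodge classes on complex abelian varieties are motivated (Th\'eor\`eme~0.6.2).
\item[(A3)] Motivated cycles are absolutely Hodge. For a variety over a number field $K$, every motivated cycle over $\C$ is defined over a finite extension of $K$, and it is defined over $K$ if it is Galois invariant (Section~2.5).
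\item[(A4)] Under the Lefschetz standard conjecture, motivated cycles are algebraic (Section~2.1).
\end{enumerate}
By (A1), an injective motivated map has a motivated left inverse. Hence \emph{a vector is motivated as soon as its image under an injective motivated map is motivated}.

Let $Y$ be smooth and quasi-projective, and let $\overline{Y}$ be a smooth projective compactification whose boundary $\bigcup_j Y_j$ has simple normal crossings. By \cite{hodge2}, the \emph{pure part} $P^i(Y):=W_iH^i(Y)$ is the cokernel of the Gysin map $\bigoplus_jH^{i-2}(Y_j)\to H^i(\overline{Y})$, so it is a motive. A morphism $Y'\to Y$ extends to suitable compactifications, and if it is proper then $Y'$ is the full preimage of $Y$. It follows that the motive $P^i(Y)$ does not depend on $\overline{Y}$, and that pull-backs, proper push-forwards, cup products and K\"unneth decompositions are motivated on pure parts.

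\subsection{Coefficient systems}

We call a polarizable variation of $\Q$-Hodge structure $T$ on $Y$ \emph{abelian} if it is a direct summand of a finite sum of variations $R^ja_*\Q(r)$, for projective abelian schemes $a\colon A\to Y$. By Weil restriction, this can be checked on a finite \'etale cover of $Y$. A \emph{coefficient system} is the image in $T\otimes\C$ of an idempotent of $\End(T)\otimes\C$, where $T$ is abelian. Morphisms of coefficient systems are induced by complex linear combinations of morphisms of variations. For a coefficient system $S$ of weight $w$ we let $P^i(Y,S)$ be the part of $H^i(Y,S)$ of weight $i+w$, which is the lowest possible weight.

The next lemma is a form of Andr\'e's deformation principle \cite[Th\'eor\`eme~0.5]{andre}.

\begin{lemma}\label{functoriality}
The spaces $P^i(Y,S)$ are motives in a natural way. Pull-backs, proper push-forwards, cup products, and the maps induced by morphisms of coefficient systems are motivated.
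\end{lemma}

\begin{proof}
For an abelian scheme $a\colon A\to Y$, the space $H^i(Y,R^ja_*\C)$ is the $2^j$-eigenspace of $[2]^*$ in $H^{i+j}(A)$. Hence its pure part is a direct summand of the motive $P^{i+j}(A)$. It suffices to show that a morphism of variations $t\colon R^ja_*\Q\to R^{j'}a'_*\Q(r)$ induces a motivated map on pure parts. Indeed, we can then take images of idempotents, the result is independent of all choices, and the other operations are induced by the corresponding operations on abelian schemes.

We may assume that $Y$ is connected. Let $A''=A\times_YA'$, with projections $p$ and $p'$. We view $t$ as a flat family of Hodge classes $t_y$ on the fibres $A''_y$. By the global invariant cycle theorem \cite[Th\'eor\`eme~4.1.1]{hodge2}, the class $t_y$ lies in the image of $P^*(A'')\to H^*(A''_y)$. It is motivated by (A2), so by (A1) it has a motivated preimage $\tilde t$. The motivated map $\alpha\mapsto p'_*(p^*\alpha\cup\tilde t)$ respects the Leray filtrations and induces $t$ on the graded pieces. Composing with the projection to the appropriate eigenspace of $[2]^*$ gives the claim.
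\end{proof}

The following is well known, compare \cite{milne}.

\begin{lemma}\label{abelian type}
Let $G$ be the group of a Shimura datum whose adjoint datum is $\Q$-simple of type $A$, or of type $D_n^{\R}$ with $n\geq5$. Let $T$ be a rational representation of $G$ on which the datum defines pure polarizable $\Q$-Hodge structures. Then the associated variations on connected Shimura varieties of neat level are abelian.
\end{lemma}

\begin{proof}
By \cite[2.3.7--2.3.10]{deligneshimura}, some finite \'etale cover carries an abelian scheme $A$ which comes from a datum of Hodge type with the same adjoint datum and with simply connected derived group. Let $G'$ be the generic Mumford--Tate group of $T\oplus H_1(A)$. Its derived group acts faithfully on $H_1(A)$. Hence $G'$ acts faithfully on $H_1(A)\oplus T_0$, where $T_0$ is a faithful representation of the maximal abelian quotient of $G'$. Now $T_0$ is a constant polarizable Hodge structure of CM type, so it lies in the tensor category generated by a CM abelian variety $A_0$. Therefore $T$ is a summand of a sum of tensor constructions on $H_1(A\times A_0)$.
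\end{proof}

\subsection{Quaternionic Shimura varieties}\label{section quaternionic}

From now on $F,\pi,B_1,B_2$ and $\Sigma$ are as in Theorem~\ref{main theorem}, and $d=|\Sigma|$. We may assume that $B_1\not\cong B_2$ and that $B_2$ is a division algebra. Let $\pi_i$ be the transfer of $\pi$ to $B_i^\times$. For a small compact open subgroup $K_i\subset\widehat{B}_i^\times$ we put
\[
X_i:=B_i^\times\backslash\big((\C\setminus\R)^\Sigma\times\widehat{B}_i^\times\big)/K_i,\qquad L_i:=\bigotimes_\sigma\Sym^{k_\sigma-2}(\C^2)\otimes{\det}^{(w-k_\sigma)/2},
\]
where $w\equiv k_\sigma\pmod 2$ is chosen such that $\pi_i$ has cohomology with coefficients in $L_i$. The centre acts on $L_i$ and on its Galois conjugates by the same power of the norm. Hence $L_i$ is a coefficient system by Lemma~\ref{abelian type}.

By \cite{ms,harder}, the $\pi_i$-part of $H^*(X_i,L_i)$ is a direct summand for the Hecke algebra, it is concentrated in degree $d$, and it agrees with the $\pi_i$-part of $H_c^*(X_i,L_i)$. In particular it is pure. It has the form
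\[
\pi_{i,f}^{K_i}\otimes M(\pi,B_i),\qquad M(\pi,B_i)=\bigoplus_{J\subset\Sigma}M(\pi,B_i)^J.
\]
Here $M(\pi,B_i)^J$ is a line, represented by cuspidal harmonic forms which have type $(1,0)$ at the places in $J$ and type $(0,1)$ at the places in $J^c=\Sigma\setminus J$. We say that these forms have \emph{type $J$}. By Lemma~\ref{functoriality} the Hecke operators are motivated, so $M(\pi,B_i)$ is a motive, which is independent of $K_i$. It has a form with coefficients in a number field $E$. It descends uniquely to $\Qbar$ by (A3), since the varieties involved are defined over $\Qbar$.

In the same way $L_i^\vee$ gives a motive $M(\pi^\vee,B_i)$. The Poincar\'e pairing between $M(\pi,B_i)$ and $M(\pi^\vee,B_i)$ is perfect and matches the types $J$ and $J^c$. For $i=2$ it is motivated, as $X_2$ is projective.

\subsection{Skew-hermitian spaces}\label{section skew}

Let $B$ be the quaternion algebra in the Brauer class of $B_1\otimes B_2$. It is a division algebra which is split at all real places, and $\pi$ has a transfer $\pi_B$ to $B^\times$. We fix a totally real quadratic extension $F'/F$ in which no ramified place of $B$ splits, and an isomorphism $B\otimes_FF'\cong M_2(F')$. Let $\sigma',\sigma''$ be the places of $F'$ above a real place $\sigma$. They give two isomorphisms $B_\sigma\cong M_2(\R)$. After conjugating by a diagonal matrix over $F'$ with suitable signs, we may assume that these differ by an element of $\SL_2(\R)$. We always identify $B_\sigma$ with $M_2(\R)$ by means of $\sigma'$.

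By a \emph{$B$-space} we mean a finite right $B$-module $V$ with a non-degenerate alternating $F$-bilinear form satisfying $[xb,y]=[x,y\bar b]$. Such a form is the reduced trace of a unique skew-hermitian form. At a real place we have
\[
V\otimes_{F,\sigma}\R=V_\sigma\otimes\R^2,\qquad[\ ,\ ]=(\ ,\ )\otimes\det,
\]
with a real quadratic space $V_\sigma$ whose dimension is twice the rank of $V$. We put $V_\infty=\bigoplus_\sigma V_\sigma$. Let $G_V$ be the identity component of the isometry group of $V$, viewed as a group over $\Q$. Then $G_V(\R)=\prod_\sigma\SO(V_\sigma)$. A superscript $+$ indicates the intersection with the identity component of this real group.

Let $H=\Res_{F/\Q}(B_1^1\times B_2^1)$, where the superscript denotes the elements of reduced norm one. By \cite[Chapter~2]{ipperiods} there is a $B$-space $W$ of rank $2$ for which $G_W$ is the quotient of $H$ by the diagonal $\Res_{F/\Q}\mu_2$, and $W_\sigma\otimes\C\cong\C^2\boxtimes\C^2$. The space $W_\sigma$ has signature $(2,2)$ for $\sigma\in\Sigma$ and is definite otherwise. After scaling the form by an element of $F^\times$, we assume that it is positive definite for $\sigma\notin\Sigma$.

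\subsection{The oscillator representation}\label{section oscillator}

For a $B$-space $V$, let $\omega_V=\omega_{V,\infty}\otimes\omega_{V,f}$ be the smooth irreducible representation of the adelic Heisenberg group of $V$ for the standard additive character, and let $\theta$ be its theta functional \cite{weil}. We realize $\omega_{V,\infty}$ on the Schwartz space $\mathcal{S}(V_\infty)$, using the Lagrangian $V_\infty\otimes(1,0)$, and we let $G_V(\R)^+$ act by linear substitutions. The rational symplectic group acts on $\omega_V$ and fixes $\theta$. Hence there is a unique action of $G_V(\Q)^+$ on $\omega_{V,f}$, compatible with its action on the Heisenberg group, such that
\begin{equation}\label{theta invariance}
\theta(\gamma\Psi\otimes\gamma\phi)=\theta(\Psi\otimes\phi)\qquad(\Psi\in\mathcal{S}(V_\infty),\ \phi\in\omega_{V,f}).
\end{equation}
We need three standard properties.
\begin{enumerate}
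\item[(T1)] For an orthogonal sum, $\omega_V$ and $\theta$ are the tensor products of those of the summands.
\item[(T2)] In the Schr\"odinger model of a rational Lagrangian, $\theta$ is the sum over its rational points.
\item[(T3)] For every $\Psi\neq0$ there is a $\phi$ with $\theta(\Psi\otimes\phi)\neq0$.
\end{enumerate}
For (T3), note that the theta function of a non-zero vector is a non-zero continuous function on the adelic Heisenberg group, that it is invariant under $V$, and that $V$ is dense in $V\otimes_\Q\R$.

For $V=W$, the group $B^1(\A_F)\times H(\A)$ acts smoothly on $\omega_W$, and its rational points fix $\theta$. As $H(\R)$ is connected and semisimple, this action is compatible with the ones just described. Let $\mathcal{A}_\pi$ be the space of restrictions to $H(\A)$ of the automorphic forms in $\pi_1\boxtimes\pi_2$. It does not change if $\pi_1$ or $\pi_2$ is twisted by a character, and in particular it is stable under complex conjugation. Ichino and Prasanna proved that the theta lift of $\pi_B$ to the similitude group of $W$ is $\pi_1\boxtimes\pi_2$. Restricted to $H(\A)$, their result reads as follows.

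\begin{theorem}[{\cite[Chapter~4]{ipperiods}}]\label{IP}
Every function in $\mathcal{A}_\pi$ is a linear combination of functions
\[
h\mapsto\int_{B^1(F)\backslash B^1(\A_F)}\theta\big((g,h)\Psi\big)f(g)\,dg\qquad(\Psi\in\omega_W,\ f\in\pi_B).
\]
\end{theorem}

The scaling of the form on $W$ is harmless here. Indeed, every element of $F^\times$ is the reduced norm of some $b\in B^\times$, and the similitude $x\mapsto xb$ commutes with $H$ and normalizes $B^1$.

\section{Restriction to orthogonal Shimura varieties}\label{section restriction}

Put $n=2d+3$. Let $U$ be a quadratic space of dimension $n$ over $F'$ which has signature $(n-2,2)$ at the places $\sigma'$ with $\sigma\in\Sigma$, and which is positive definite at all other real places. We consider
\[
V:=U\otimes_{F'}F'^{\,2},\qquad[\ ,\ ]:=\mathrm{Tr}_{F'/F}\big((\ ,\ )\otimes\det\big).
\]
Via $B\subset M_2(F')$ this is a $B$-space of rank $n$, and $V_\sigma\cong U_{\sigma'}\oplus U_{\sigma''}$. Thus $V_\sigma$ has signature $(2n-2,2)$ for $\sigma\in\Sigma$ and $(2n,0)$ otherwise. We write $G=G_V$. It contains $G_U=\Res_{F'/\Q}\SO(U)$.

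\begin{lemma}\label{embedding}
There is an orthogonal decomposition $V\cong W\oplus W'$ of $B$-spaces in which every $W'_\sigma$ is positive definite.
\end{lemma}

\begin{proof}
Let $W^-$ be $W$ with the negative form. The space $V\oplus W^-$ has rank at least $7$, and we claim that it splits off two hyperbolic planes at every place. At a finite place where $B$ is ramified, this holds because anisotropic skew-hermitian spaces have rank at most $3$. Where $B$ is split, we need the associated quadratic space to have Witt index at least $4$. This is clear at finite places, and at real places the signature is $(2n,4)$.

By the theorem of Kneser and Springer, a skew-hermitian space of rank at least $3$ is isotropic if it is so at every place; see \cite[Chapter~10, \S\S3--4]{scharlau} for this and for the local result. Applying it twice, we find that $V\oplus W^-$ is the sum of two hyperbolic planes and a space $W'$. The sum of two hyperbolic planes is isometric to $W\oplus W^-$, so Witt cancellation gives $V\cong W\oplus W'$. Comparing signatures finishes the proof.
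\end{proof}

For $\sigma\in\Sigma$ let $D_\sigma$ be the space of negative definite planes in $V_\sigma$. We fix an orientation of the tautological plane bundle on $D_\sigma$. It determines a complex structure, for which the Hodge circle at a point rotates the corresponding plane. Let $\lambda_\sigma$ be the invariant Euler form of this bundle. Up to sign it is a K\"ahler form, and it is the Chern form of an equivariant holomorphic line bundle. The product $D=\prod_{\sigma\in\Sigma}D_\sigma$ is a component of a Shimura datum for $G$ of type $D_n^\R$. The planes contained in the $U_{\sigma'}$, respectively in the $W_\sigma$, form complex submanifolds $D_U$ and $D_W$.

For a neat arithmetic subgroup $\Gamma\subset G(\Q)^+$ we put $X=\Gamma\backslash D$. By Lemma~\ref{abelian type}, every complex algebraic representation $S$ of $G$ defines a coefficient system on $X$. For $g\in G(\Q)^+$ we have a map
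\[
Z_g:=\big(g^{-1}\Gamma g\cap G_U(\Q)^+\big)\backslash D_U\longrightarrow X,\qquad z\mapsto gz.
\]
The variety $Z_g$ is projective, since $U$ is definite at the places $\sigma''$. All maps between arithmetic quotients that occur below are algebraic by \cite{bb,borelextension}.

\begin{proposition}\label{injectivity}
We have $H^{2d}(X,S)=P^{2d}(X,S)$, and there are $g_1,\dots,g_r\in G(\Q)^+$ such that the restriction map
\[
H^{2d}(X,S)\longrightarrow\bigoplus_{j=1}^rH^{2d}(Z_{g_j},S)
\]
is injective.
\end{proposition}

Results of this type go back to Oda. The idea of reducing to invariant classes is taken from Venkataramana \cite{venkataramana}, who treats compact quotients; see Nair \cite{nair} for non-compact ball quotients. Our $X$ may be non-compact and we need coefficients, so we give a proof in two lemmas. Let
\[
\mathcal{H}:=\varinjlim_\Gamma H^{4d}(\Gamma\backslash D,\C),
\]
with its natural action of $G(\Q)^+$.

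\begin{lemma}\label{functional}
We have $H^{2d}(X,S)=P^{2d}(X,S)$. Moreover, there is a $G(\Q)^+$-invariant linear functional $\ell$ on $\mathcal{H}$ such that, for all $X$ and $S$, the pairing
\[
H^{2d}(X,S)\times H^{2d}(X,S^\vee)\to\C,\qquad(\alpha,\beta)\mapsto\ell(\alpha\cup\beta),
\]
is perfect.
\end{lemma}

\begin{proof}
We have $m:=\dim X=d(4d+4)$. Let $X^*$ be the Baily--Borel compactification, and let $\kappa\in H^2(X^*)$ be the class of the ample extension of the canonical bundle. Since $G$ is almost $\Q$-simple, a proper rational boundary component of $D$ is a product of proper boundary components of the $D_\sigma$. These have dimension at most $1$, so
\begin{equation}\label{boundary}
\dim(X^*\setminus X)\leq d.
\end{equation}
Hence $H_c^j(X)\to H^j(X^*)$ is bijective for $j>2d+1$. Let $\delta_X\in H_c^{2m-4d}(X)$ be the class which maps to $\kappa^{m-2d}$. By uniqueness, it is compatible with pull-back along changes of level and translations by $G(\Q)^+$. Therefore
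\[
\ell(\gamma):=\frac{1}{\vol(X)}\int_X\gamma\cup\delta_X
\]
is a well-defined invariant functional on $\mathcal{H}$.

Embed $X^*$ into projective space by a power of the canonical bundle, and let $C$ be a general linear section of dimension $2d+1$. By \eqref{boundary} it is a smooth projective subvariety of $X$, and $\ell(\gamma)$ is a fixed non-zero multiple of $\int_C\gamma\cup\kappa$. By the Lefschetz theorem for quasi-projective varieties \cite[Part~II]{gm}, the pair $(X,C)$ is $(2d+1)$-connected. Hence $H^{2d}(X,S)\to H^{2d}(C,S)$ is bijective, and likewise for $S^\vee$. This shows that $H^{2d}(X,S)$ is pure. The pairing is perfect by Poincar\'e duality and the hard Lefschetz theorem on $C$ with coefficients in a polarizable variation \cite[\S2]{zucker}.
\end{proof}

Let $\mathcal{N}\subset\mathcal{H}$ be the subspace of classes whose restrictions to all the $Z_g$ vanish. It is stable under $G(\Q)^+$.

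\begin{lemma}\label{averaging}
The functional $\ell$ vanishes on $\mathcal{N}$.
\end{lemma}

\begin{proof}
By \eqref{boundary}, the boundary of $X^*$ has codimension greater than $4d$, so $H^{4d}(X)$ is the intersection cohomology of $X^*$ in this degree. By Zucker's conjecture, proved in \cite{looijenga,saperstern}, it is therefore the space of square-integrable harmonic $4d$-forms on $X$. The $L^2$-product divided by $\vol(X)$ is a $G(\Q)^+$-invariant inner product on $\mathcal{H}$.

For each $\Gamma$ let $\nu_\Gamma$ be the vector in the finite-dimensional space $\mathcal{N}^\Gamma$ which represents the restriction of $\ell$. If $\Gamma'$ is normal in $\Gamma$, then $\nu_{\Gamma'}$ is fixed by $\Gamma$ and hence equals $\nu_\Gamma$. Thus $\nu=\nu_\Gamma$ is independent of $\Gamma$, and consequently it is fixed by $G(\Q)^+$. By real approximation, its harmonic representative is a $G(\R)^+$-invariant form on $D$.

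The compact dual of $D_\sigma$ is a quadric of dimension $4d+4$. So the invariant forms of degree at most $4d$ on $D_\sigma$ are polynomials in $\lambda_\sigma$, and $\nu$ is a polynomial of degree $2d$ in the $\lambda_\sigma$. Each factor of $D_U$ has dimension $2d+1$, so the monomials of degree $2d$ restrict to linearly independent invariant forms on $D_U$. These are harmonic on the compact quotients of $D_U$, hence linearly independent in cohomology. As $\nu\in\mathcal{N}$, we get $\nu=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{injectivity}]
If $\alpha\in H^{2d}(X,S)$ restricts to zero on every $Z_g$, then $\alpha\cup\beta\in\mathcal{N}$ for all $\beta\in H^{2d}(X,S^\vee)$. The two lemmas give $\alpha=0$. Finitely many $g$ suffice because $H^{2d}(X,S)$ is finite-dimensional.
\end{proof}

\section{Theta series and motivated classes}\label{section theta}

\subsection{The Schwartz form and the theta series}

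We use the Schwartz form of Kudla and Millson \cite{km}, in its description by the Thom form of Mathai and Quillen \cite{mq,branchereau}.

Let $x=(x_\sigma)\in V_\infty$ and $\sigma\in\Sigma$. Orthogonal projection of $x_\sigma$ defines a section $s=s_{x_\sigma}$ of the tautological plane bundle on $D_\sigma$. We equip this bundle with the metric $-(\ ,\ )$ and with its invariant connection $\nabla$. Writing $\nabla s^1,\nabla s^2$ for the components of $\nabla s$ in an oriented orthonormal frame, we put
\begin{equation}\label{thom form}
u_\sigma(x):=e^{-2\pi|s|^2}\big(\lambda_\sigma+2\,\nabla s^1\wedge\nabla s^2\big),\qquad u(x):=\bigwedge_{\sigma\in\Sigma}u_\sigma(x).
\end{equation}
The form $u_\sigma(x)$ is the pull-back under $s$ of the Gaussian Thom form, which is closed and has integral $1$ over each fibre. At a plane $z$, let $x_{\sigma,\alpha}$ be orthonormal coordinates on $z^\perp$, and let $\xi_{\alpha1},\xi_{\alpha2}$ be the corresponding basis of the cotangent space $\Hom(z,z^\perp)^\vee$. Then
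\begin{equation}\label{explicit form}
\nabla s^1\wedge\nabla s^2=\Big(\sum_\alpha x_{\sigma,\alpha}\xi_{\alpha1}\Big)\wedge\Big(\sum_\alpha x_{\sigma,\alpha}\xi_{\alpha2}\Big).
\end{equation}
This form is fixed by $\SO(z)$, so $u_\sigma(x)$ has type $(1,1)$.

Following \cite{fm}, we attach symmetric powers of $x$ as coefficients. From now on we let
\[
S:=\bigotimes_\sigma\Sym^{k_\sigma-2}(V_\sigma\otimes\C),\qquad\Phi_V(x):=e^{-\pi(x,x)}\,u(x)\otimes\bigotimes_\sigma x_\sigma^{k_\sigma-2},
\]
where $(x,x)=\sum_\sigma(x_\sigma,x_\sigma)$. The majorant
\begin{equation}\label{majorant}
|x|_z^2:=(x,x)+2\sum_{\sigma\in\Sigma}|s_{x_\sigma}(z)|^2
\end{equation}
is positive definite. Hence $\Phi_V$ is a closed, $G(\R)^+$-invariant $2d$-form on $D$ with values in $\mathcal{S}(V_\infty)\otimes S$. For $\phi\in\omega_{V,f}$ we obtain a closed $S$-valued $2d$-form
\[
\Theta_V(\phi):=\theta(\Phi_V\otimes\phi)
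\]
on $D$. By \eqref{theta invariance}, its pull-back along $g\in G(\Q)^+$, with $g$ also acting on $S$, is $\Theta_V(g^{-1}\phi)$.

Every $\phi$ is fixed by a neat arithmetic subgroup $\Gamma$, so that $\Theta_V(\phi)$ descends to $X$. To see this, choose a small adelic lattice fixing $\phi$. Its fixed space is an irreducible module for the Heisenberg group of the dual lattice. By Schur's lemma, a small congruence subgroup of $G(\Q)^+$ acts on this space through a character. This character has finite order, because $G(\R)^+$ has Kazhdan's property (T).

\subsection{The Fourier expansion along orthogonal Shimura varieties}

We now restrict the theta series to $D_U$, where it becomes a sum over the vectors of $U$.

\begin{proposition}\label{fourier}
Let $\phi\in\omega_{V,f}$. For a sufficiently small arithmetic subgroup $\Gamma_U\subset G_U(\Q)^+$, the restriction of $\Theta_V(\phi)$ to $Z=\Gamma_U\backslash D_U$ defines a motivated class in $H^{2d}(Z,S)$.
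\end{proposition}

\begin{proof}
We pass to the Schr\"odinger model of the rational Lagrangian $U\otimes(1,0)$, in which $\phi$ is a Schwartz function on $U\otimes\A_f$. By our choices in Section~\ref{section skew}, the archimedean change of model is the identity in the variables $x'\in\bigoplus_\sigma U_{\sigma'}$. In the positive definite variables $x''\in\bigoplus_\sigma U_{\sigma''}$ it is given by elements of the metaplectic cover of $\SL_2(\R)$, so it commutes with $\prod_\sigma\SO(U_{\sigma''})$.

On $D_U$ the form $u(x)$ depends only on $x'$. Hence, in the new model, $\Phi_V$ restricts to $u(x)\otimes v(x)$, where $v$ is a $G_U(\R)^+$-equivariant $S$-valued function of the shape
\[
v(x)=e^{-\pi(x',x')}\sum_jp_j(x')\Psi_j(x'').
\]
Here the sum is finite, the $p_j$ are $S$-valued polynomials, and the $\Psi_j$ are Schwartz functions. By (T2) we obtain
\[
\Theta_V(\phi)|_{D_U}=\sum_{x\in U}\phi(x)\,u(x)\otimes v(x).
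\]
We choose $\Gamma_U$ neat and such that the function $\phi$ is $\Gamma_U$-invariant. The series converges absolutely and uniformly on compact sets, $Z$ is compact, and the motivated classes form a subspace of the finite-dimensional space $H^{2d}(Z,S)$. So it suffices to show that for each $x\in U$ the class of
\[
\Theta_x:=\sum_{y\in\Gamma_Ux}u(y)\otimes v(y)
\]
is motivated.

We have $\Theta_0=\bigwedge_\sigma\lambda_\sigma\otimes v(0)$. The $\lambda_\sigma$ represent algebraic classes on $Z$. The vector $v(0)$ is fixed by $G_U$, so it defines a morphism of coefficient systems $\C\to S$. Thus $[\Theta_0]$ is motivated by Lemma~\ref{functoriality}.

Now let $x\neq0$. The orbit $\Gamma_Ux$ lies in a lattice. The norms $(y,y)$ and $(y',y')$ are constant on it, so $v(y)$ grows at most polynomially. By \eqref{majorant}, for $z$ in a compact set we have $\sum_\sigma|s_{y_\sigma}(z)|^2\geq c\|y\|^2-c'$ with $c>0$. Therefore the series
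\[
\Theta_{x,t}:=\sum_{y\in\Gamma_Ux}u(ty)\otimes v(y)\qquad(t\geq1)
\]
converges locally uniformly with all derivatives. The same is true for the series on $[1,\infty)\times D_U$ obtained by pulling back the Thom forms under $(t,z)\mapsto t\,s_{y_\sigma}(z)$. That series is a closed form on $[1,\infty)\times Z$, so the class of $\Theta_{x,t}$ is independent of $t$.

Let $t\to\infty$. By the same estimate, on a compact set the sum of all but finitely many terms tends uniformly to zero. If $x$ is not totally positive, then for each $y$ one of the sections $s_{y_\sigma}$ vanishes nowhere on $D_U$, and we get $[\Theta_x]=0$. If $x$ is totally positive, the sections $s_{y_\sigma}$ vanish transversally along the submanifold $D_y\subset D_U$ of planes orthogonal to $y$, and $u(ty)$ tends to the current of integration over $D_y$. Hence $[\Theta_x]$ is the push-forward of the flat section $v(x)$ along the map of projective varieties
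\[
Z_x:=\Gamma_{U,x}\backslash D_x\longrightarrow Z.
\]
The vector $v(x)$ is fixed by the $\Q$-group $\Res_{F'/\Q}\SO(x^\perp)$, which contains the Hodge circles at the points of $D_x$. So it defines a morphism of coefficient systems $\C\to S$ on $Z_x$, and $[\Theta_x]$ is motivated by Lemma~\ref{functoriality}.
\end{proof}

\begin{theorem}\label{theta motivated}
Let $\phi\in\omega_{V,f}$ be fixed by $\Gamma$. Then $[\Theta_V(\phi)]\in H^{2d}(X,S)$ is motivated.
\end{theorem}

\begin{proof}
By Proposition~\ref{injectivity}, the space $H^{2d}(X,S)$ is a motive, and restriction to finitely many $Z_g$ is an injective motivated map. This remains true if the $Z_g$ are replaced by finite covers. The restriction of $\Theta_V(\phi)$ to $Z_g$ is the restriction of $\Theta_V(g^{-1}\phi)$ to $D_U$. By Proposition~\ref{fourier} its class is motivated on a finite cover. The theorem now follows from (A1).
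\end{proof}

\section{The Jacquet--Langlands correspondence}\label{section JL}

We now pull the theta classes back to $D_W$, using Lemma~\ref{embedding}. As a complex manifold with an action of $H(\R)$, the domain $D_W$ is a product of $2d$ half-planes. We identify it with a connected component of $(\C\setminus\R)^\Sigma\times(\C\setminus\R)^\Sigma$. For a small arithmetic subgroup $\Gamma_H\subset H(\Q)$, the variety $Y=\Gamma_H\backslash D_W$ then maps to $X$, and it is a finite \'etale cover of a component of $X_1\times X_2$.

The projections $V_\sigma\otimes\C\to W_\sigma\otimes\C=\C^2\boxtimes\C^2$ induce a $G_W$-equivariant map
\[
\mathrm{pr}\colon S\longrightarrow L:=\bigotimes_\sigma L_\sigma,\qquad L_\sigma:=\Sym^{k_\sigma-2}(\C^2)\boxtimes\Sym^{k_\sigma-2}(\C^2).
\]
On $Y$, the system $L$ is the pull-back of $L_1\boxtimes L_2^\vee$. Indeed, $G_W$ is also the quotient of the group of pairs $(b_1,b_2)$ of equal reduced norm by the diagonal scalars, which act trivially on $L_1\boxtimes L_2^\vee$. The Hodge homomorphisms into $G_W$ coming from $X$ and from $X_1\times X_2$ agree in the adjoint group, hence they are equal. In particular, $\mathrm{pr}$ is a morphism of coefficient systems.

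Define the $L$-valued forms $\Phi_W$ and $\Theta_W(\phi)$ on $D_W$, for $\phi\in\omega_{W,f}$, by applying the formulas of Section~\ref{section theta} to $W$ and then projecting to $L$. The following step is an instance of the embedding trick of Borcherds \cite[Section~8]{borcherds}.

\begin{proposition}\label{motivated on Y}
For every $\phi\in\omega_{W,f}$ and sufficiently small $\Gamma_H$, the class of $\Theta_W(\phi)$ lies in $P^{2d}(Y,L)$ and is motivated.
\end{proposition}

\begin{proof}
On $D_W$ we have $\mathrm{pr}\,\Phi_V=\Phi_W\otimes\Psi_0$, where $\Psi_0$ is the Gaussian of the positive definite space $W'_\infty$. By (T3) there is a $\phi'\in\omega_{W',f}$ with $\theta(\Psi_0\otimes\phi')=1$. Then (T1) gives
\[
\Theta_W(\phi)=\mathrm{pr}\,\Theta_V(\phi\otimes\phi')|_{D_W}.
\]
The claim follows from Theorem~\ref{theta motivated} and Lemma~\ref{functoriality}.
\end{proof}

It remains to see that these classes detect every Hodge type of $\pi$.

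\begin{proposition}\label{nonvanishing}
Let $J\subset\Sigma$. At sufficiently small levels there are cuspidal harmonic forms $\eta_1$ of type $J^c$ for $\pi_1^\vee$ and $\eta_2$ of type $J$ for $\pi_2$, and a vector $\phi\in\omega_{W,f}$, such that
\[
\int_Y\Theta_W(\phi)\wedge(\eta_1\boxtimes\eta_2)\neq0.
\]
\end{proposition}

\begin{proof}
The group $\widehat{B}_i^\times$ acts transitively on the components of the tower of the $X_i$. So we can choose $\eta_1$ and $\eta_2$ such that $\eta=\eta_1\boxtimes\eta_2$ does not vanish identically on $D_W$.

Fix $z\in D_W$, with stabilizer $K_\infty\subset H(\R)$. For $\sigma\in\Sigma$, the $\sigma$-component of $K_\infty$ surjects onto $\SO(z_\sigma^\perp)\times\SO(z_\sigma)$, where $z_\sigma^\perp\subset W_\sigma$ is the positive plane. We write weights with respect to this torus. Let $\mathfrak{p}_\sigma$ be the complexified tangent space of the $\sigma$-factor of $D_W$. Using an $H$-invariant identification $L^\vee\cong L$, we view $\Theta_W(\phi)$ and $\eta$ as functions on $H(\Q)\backslash H(\A)$ with values in
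\[
\Lambda:=\Big(\bigotimes_{\sigma\in\Sigma}{\textstyle\bigwedge^2}\mathfrak{p}_\sigma^\vee\Big)\otimes L.
\]
The wedge product is a $K_\infty$-invariant perfect pairing on $\Lambda$.

The weights of $\bigwedge^2\mathfrak{p}_\sigma^\vee$ with extreme first entry are $(\pm2,0)$, and those of $L_\sigma$ are $(\pm(k_\sigma-2),0)$. Each has multiplicity one. Hence, for $\varepsilon\in\{\pm1\}^\Sigma$, the subspace $\Lambda_\varepsilon\subset\Lambda$ which has weight $(\varepsilon_\sigma k_\sigma,0)$ at every $\sigma\in\Sigma$ is an irreducible $K_\infty$-module, dual to $\Lambda_{-\varepsilon}$.

At $\sigma\in\Sigma$, each $\eta_i$ takes values in an extreme weight line for its copy of $\SO(2)\subset\SL_2(\R)$. So $\eta$ takes values in a line of weight $(\pm k_\sigma,0)$ or $(0,\pm k_\sigma)$. The latter two lines consist of forms of type $(2,0)$ and $(0,2)$, whereas $\eta$ has type $(1,1)$ at $\sigma$. Thus $\eta$ takes values in $\Lambda_{-\varepsilon}$ for some $\varepsilon$. Its coordinates $f_a$ in a basis of $\Lambda_{-\varepsilon}$ span a non-zero irreducible $K_\infty$-module $\mathcal{F}\subset\mathcal{A}_\pi$.

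Let $\Psi_a$ be the coordinates of the $\Lambda_\varepsilon$-component of $\Phi_W$ at $z$, in the dual basis. By \eqref{thom form} and \eqref{explicit form}, they span the irreducible $K_\infty$-module $\mathcal{E}$ generated by the functions
\begin{equation}\label{harmonics}
\prod_{\sigma\in\Sigma}(x_{\sigma,1}\pm ix_{\sigma,2})^{k_\sigma}\prod_{\sigma\notin\Sigma}p_\sigma(x_\sigma)\cdot e^{-\pi|x|_z^2},
\end{equation}
where the signs are determined by $\varepsilon$ and $p_\sigma$ is harmonic and homogeneous of degree $k_\sigma-2$. Consider the integrals
\[
I(g,\Psi,\phi,f):=\int_{H(\Q)\backslash H(\A)}\theta\big((g,h)(\Psi\otimes\phi)\big)f(h)\,dh\qquad(g\in B^1(\A_F),\ f\in\mathcal{F}).
\]
By strong approximation, the integral in the proposition is a non-zero multiple of the sum $\sum_aI(1,\Psi_a,\phi,f_a)$. By Schur's lemma, $I(1,\Psi_a,\phi,f_b)$ is a scalar matrix. So it suffices to find $\phi$ such that $I(1,\cdot,\phi,\cdot)$ does not vanish on $\mathcal{E}\times\mathcal{F}$.

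Take $0\neq f\in\mathcal{F}$ and apply Theorem~\ref{IP} to $\bar f$. Since $\int|f|^2\neq0$, there are $\Psi$ and $\phi$ for which $I(\cdot,\Psi,\phi,f)$ is not identically zero. By continuity we may take $\Psi$ in the Fock space, that is, of the form $e^{-\pi|x|_z^2}$ times a polynomial. By $K_\infty$-invariance we may further take it in the isotypic component of $\mathcal{E}$.

We claim that this isotypic component is generated by $\mathcal{E}$ under the Lie algebra of $B^1(F\otimes\R)$. This is a simple case of Howe's theory of harmonics \cite{howe}, and it can be checked place by place in the Fock model. There the functions \eqref{harmonics} correspond, up to scalars, to their polynomial factors, since these are harmonic. For $\sigma\in\Sigma$, the component is $(x_1\pm ix_2)^{k_\sigma}\C[r_+,r_-]$, where $r_+$ and $r_-$ are the sums of the squares of the coordinates on the two planes. The raising and lowering operators of $\mathfrak{sl}_2$ act as non-zero multiples of $r_+$ and $r_-$, up to terms which lower the degree. For $\sigma\notin\Sigma$, the component consists of the harmonic polynomials of degree $k_\sigma-2$ times $\C[r]$, where $r$ is the quadratic form, and one of the two operators acts as a non-zero multiple of $r$. The claim follows by induction on the degree.

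Applying the Lie algebra to $\Psi$ amounts to differentiating $I$ in $g$. Hence we may take $\Psi\in\mathcal{E}$. Finally, $I$ is continuous in $g$ and left invariant under $B^1(F)$, which is dense in $B^1(F\otimes\R)$. So $I(g,\Psi,\phi,f)\neq0$ for some $g$ with trivial archimedean component. Replacing $\phi$ by $g\phi$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main theorem}]
Fix $J\subset\Sigma$ and choose $\eta_1,\eta_2,\phi$ as in Proposition~\ref{nonvanishing}. By Proposition~\ref{motivated on Y}, the push-forward of $[\Theta_W(\phi)]$ is a motivated class in $P^{2d}(X_1\times X_2,L_1\boxtimes L_2^\vee)$. We take its K\"unneth component of bidegree $(d,d)$, project to the part belonging to $\pi_1\boxtimes\pi_2^\vee$, and contract with the finite components of $\eta_1$ and $\eta_2$. All these operations are motivated. We obtain a motivated vector
\[
\zeta_J\in M(\pi,B_1)\otimes M(\pi^\vee,B_2)=\Hom_\C\big(M(\pi,B_2),M(\pi,B_1)\big).
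\]
Since the Poincar\'e pairing on $X_2$ is motivated, $\zeta_J$ is a morphism of motives.

The matrix entries of $\zeta_J$ with respect to the lines $M(\pi,B_i)^I$ are integrals of $\Theta_W(\phi)$ against products of cuspidal harmonic forms. If $X_1$ is not compact, we use here that theta series have moderate growth and cusp forms decrease rapidly, so that these integrals compute the pairing between $H^*$ and $H_c^*$, see \cite{borelstable}. The form $\Theta_W(\phi)$ has type $(1,1)$ at each $\sigma\in\Sigma$. So its integral against a product of forms of types $I^c$ and $I'$ vanishes unless $I=I'$. This means that $\zeta_J$ maps $M(\pi,B_2)^I$ into $M(\pi,B_1)^I$ for every $I$. By Proposition~\ref{nonvanishing} it is non-zero on $M(\pi,B_2)^J$.

Thus the $\zeta_J$ are diagonal matrices, and the $J$-th entry of $\zeta_J$ is non-zero. A general linear combination of them is an isomorphism of motives with complex coefficients. The space of morphisms is obtained from the space of morphisms with coefficients in $E$ by extension of scalars, and invertibility is a Zariski open condition. Hence there is an isomorphism with coefficients in $E$. By (A3) it is defined over $\Qbar$.
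\end{proof}

\begin{proof}[Proof of Corollary~\ref{main corollary} and Theorem~\ref{theorem over Q}]
Parts (1) and (2) follow from (A3) and (A4). For (3), let $\zeta$ be an isomorphism over $\Qbar$. It is defined over a finite extension $K'/K$. By Schur's lemma, the space of maps between the two $\lambda$-adic realizations which are equivariant over $K'$ is a line. This line contains a non-zero map which is equivariant over $K$. Hence $\zeta$ is Galois invariant, and it is defined over $K$ by (A3).

The first statement of Theorem~\ref{theorem over Q} is the case $F=\Q$ and $B_1=M_2(\Q)$ of Theorem~\ref{main theorem}. By the Eichler--Shimura relations, both motives realize the Galois representation attached to $f$, see \cite{scholl,carayol}. If $f$ does not have complex multiplication, this representation is absolutely irreducible on every open subgroup \cite{ribet}, so (3) applies.
\end{proof}

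\section{Outlook: Algebraicity and other infinite places}\label{section outlook}

Our proof does not produce an algebraic cycle. The theta class is a combination of special cycles on each $Z_g$, but to return to $X$ we use a left inverse of the restriction map in Proposition~\ref{injectivity}. This inverse is of Lefschetz type, and we do not know that it is algebraic. In weights greater than $2$, the use of (A2) in Lemma~\ref{functoriality} is a further source of cycles which are only known to be motivated.

The period conjectures of Oda and Shimura suggest isomorphisms between suitable tensor products of the motives $M(\pi,B')$ for algebras with \emph{different} ramification at infinity. Our argument does not reach these. If $B_1$ and $B_2$ differ at a real place, then $B$ is ramified there and is not split by any totally real field, so the subvarieties $Z_g$ have no analogue in our construction.

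\end{document}
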